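\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\spn}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\td}{td}

\title[Failure of potential density]{Failure of Potential Density for Rationally Connected Hypersurfaces over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05; 14M22; 14G17; 14J70; 11G35}

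\begin{document}

\begin{abstract}
Let $X$ be a smooth projective rationally connected variety over a global field. A basic question is whether its rational points become Zariski dense over a finite extension. We show that the answer is negative over every global function field. For each prime $p$ we construct smooth rationally connected hypersurfaces $X$ over a finite field of characteristic $p$ such that $X(L)$ is not dense for any global function field $L$. The proof also gives a superpolynomial lower bound for the dimension in Cheng's unirationality theorem [arXiv:2508.08395].
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field. This paper concerns smooth projective varieties $X/K$ which are \emph{rationally connected}, i.e., such that two general points of $X_{\overline K}$ lie on an irreducible rational curve \cite[IV.3]{Kol}. The rational points of $X$ are \emph{potentially dense} if $X(L)$ is Zariski dense in $X_L$ for some finite extension $L/K$. Unirational varieties have this property, and a basic question is whether all rationally connected varieties have it.

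Over number fields a positive answer is conjectured, and it has been proved for many Fano varieties (see \cite{Cam,HT,Has} and, for recent work, \cite{CT}). Over the function field of a curve over an algebraically closed field, every separably rationally connected variety has a dense set of rational points. This follows from the theorems of Graber, Harris and Starr \cite{GHS} and of de Jong and Starr \cite{dJS}, together with the deformation theory of Koll\'ar, Miyaoka and Mori \cite{KMM}.

In this paper we answer the question over global function fields. In positive characteristic a rationally connected variety may be of general type. The first examples are the Fermat surfaces of degree $q+1$ studied by Shioda \cite{Shi}, where $q$ is a power of the characteristic. Larger classes were found by Shimada \cite{Sm1,Sm2} and by Cheng \cite{Cheng}. All these varieties are unirational, so their rational points are potentially dense. We know of no earlier example, over any global field, of a smooth projective rationally connected variety for which potential density was shown to fail.

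Our examples belong to the class considered by Cheng. Fix a prime $p$ and positive integers $n$ and $a$. Let $\mathcal P$ be the affine space over $\FF_p$ of forms $\Phi(x_0,\dots,x_n;y_0,\dots,y_n)$ of bidegree $(a,a)$. For a power $q$ of $p$ put
\[
X_{\Phi,q}:=Z\big(\Phi(x_0,\dots,x_n;x_0^q,\dots,x_n^q)\big)\subset\PP^n .
\]
For $q>a$ these are the hypersurfaces of profile $a+at$ in the terminology of \cite{Cheng}. The Fermat hypersurface of degree $a(q+1)$ is one of them. The following is a special case of the main unirationality result of \cite{Cheng}.

\begin{Theorem}[\cite{Cheng}]\label{thmCheng}
There is an integer $n_0(a)$, depending only on $a$, such that for $n\geq n_0(a)$ and $q>a$ a general hypersurface $X_{\Phi,q}$ over an algebraically closed field is unirational.
\end{Theorem}

We show that below this threshold there is a wide range in which $X_{\Phi,q}$ is rationally connected but has very few points over global fields.

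\begin{Theorem}\label{thmMain}
Let $p$ be a prime and let $m\geq2$, $r\geq4$, $a$ and $n$ be integers with
\[
a\geq 4r^5\qquad\text{and}\qquad 2(am)^3\leq n\leq 2^{r-2}.
\]
Let $q$ be a sufficiently large power of $p$, let $\Phi\in\mathcal P(\overline\FF_p)$ be general, and let $\FF$ be a finite field containing the coefficients of $\Phi$. Then $X:=X_{\Phi,q}$ has the following properties.
\begin{enumerate}
\item It is smooth, and $m$ general points of $X_{\overline\FF_p}$ lie on an irreducible rational curve. In particular, $X$ is rationally connected.
\item For every global function field $L\supset\FF$ the Zariski closure of $X(L)$ in $X_L$ has dimension at most $r^2$. In particular, $X(L)$ is not Zariski dense.
\end{enumerate}
\end{Theorem}

For each $m$ the inequalities can be met by taking $r$ large. For $m=2$ one may take $r=128$, $a=2^{37}$ and $n=2^{115}$. Note that one value of $q$ works for all fields $L$.

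\begin{Corollary}\label{corAll}
Over every global function field there is a smooth projective rationally connected variety whose rational points are not potentially dense.
\end{Corollary}

The second part of Theorem~\ref{thmMain} is deduced from a statement about curves of arbitrary genus over arbitrary perfect fields, see Theorem~\ref{thmHeight}. That statement also gives $n_0(a)>2^{(a/4)^{1/5}-3}$ for large $a$ (Corollary~\ref{corCheng}), so Theorem~\ref{thmCheng} does not hold with any polynomial bound. Our examples are of general type and hence not separably rationally connected. They do not decide the question for separably rationally connected varieties, nor over number fields.

The idea of the proof is as follows. A point $x$ over a function field has a height, and it has a \emph{level}, which measures how many times one can extract a $p$-th root from it. Both are multiplied by $q$ when we pass from $x$ to $y=x^q$. In a suitable limit, $x$ is therefore defined over a field of elements of small height, and $y$ over a field of elements of large level. These two fields turn out to be linearly disjoint over their intersection. Hence the single equation $\Phi(x,y)=0$ forces $\Phi$ to vanish on a product of positive-dimensional varieties.

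This is not yet a contradiction, because $X$ is covered by lines. We therefore repeat the argument, with $x$ replaced by the span of one of these varieties in a Veronese embedding. Each repetition multiplies the number of conditions on $\Phi$ by more than it multiplies the number of parameters. So the process must stop, and it can only stop at a subspace whose height is bounded, up to Frobenius, in terms of the genus. Over a global field there are only finitely many subspaces of bounded height.

Several ingredients have antecedents. Linear dependence over subfields of $p$-power elements is a standard tool in function field arithmetic, see, e.g., \cite{GV}. Comparing orders of magnitude of heights in an ultraproduct goes back to Robinson and Roquette \cite{RR}, and limits of Frobenius maps are studied in \cite{Hru}. The first step of our iteration is analogous to the ruled manifold criterion of Rouchon and Sluis in control theory \cite{Rou,Slu}. Lemma~\ref{lemCopy} is a form of Castelnuovo's argument for separating points by products of hyperplanes.

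In the next section we prove the bound on rational points. In the third section we construct the rational curves and complete the proof of Theorem~\ref{thmMain}. Appendix~\ref{appPoly} contains a calculation with polynomials needed for this construction.

\section{Frobenius twisted hypersurfaces}\label{secPoints}

Throughout this section we fix a prime $p$ and integers $r\geq 4$, $n\leq2^{r-2}$ and $a\geq4r^5$. Put $d:=r^2$.

\begin{Definition}
Let $\nu\colon\PP^n\to\PP(V)$ be the $d$-th Veronese embedding. A \emph{subspace} is a linear subspace $\Lambda$ of $V$, with coefficients in some field, and $\dim\Lambda$ is its dimension as a vector space. We say that a point $z$ of $\PP^n$ \emph{lies in} $\Lambda$ if $\nu(z)\in\PP(\Lambda)$. We identify $z$ with the corresponding one-dimensional subspace. We call $\Lambda$ \emph{small} if $\dim\Lambda\leq2^d$.
\end{Definition}

\begin{Lemma}\label{lemSmall}
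If $\Lambda$ is small then $\nu^{-1}(\PP(\Lambda))$ has dimension less than $d$.
\end{Lemma}

\begin{proof}
Otherwise a linear projection maps this set dominantly to $\PP^d$. The forms of degree $d$ on $\PP^d$ then give $\binom{2d}{d}>2^d$ linearly independent linear forms on $\Lambda$.
\end{proof}

By a \emph{function field} $L/k$ we mean the function field of a smooth projective geometrically connected curve $C$ over a perfect field $k$ of characteristic $p$. For $R\in p^{\mathbf Z}$ let $L^R$ be the subfield $\{f^R: f\in L\}$ of the perfect closure $L^{\perf}$. Powers of points are taken coordinatewise.

\begin{Definition}
The \emph{height} $h(z)$ of a point $z$ of a projective space over $L$ is the degree of the pull back of $\mathcal O(1)$ to $C$. We extend $h$ to points over $L^{\perf}$ by the rule $h(z^p)=p\,h(z)$, and we put $h(f):=h(1:f)$ for $f\in L^{\perf}$.

If $z$ is not defined over $k$ then its \emph{level} $\mu(z)$ is the largest $R\in p^{\mathbf Z}$ such that $z$ is defined over $L^R$. If $z$ is defined over $k$ then we put $\mu(z):=1$. The \emph{reduced height} of $z$ is
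\[
\delta(z):=h(z)/\mu(z)=h\big(z^{1/\mu(z)}\big).
\]
The height, level and reduced height of a subspace are those of its Pl\"ucker point.
\end{Definition}

We use the following standard properties. We have $h(z_i/z_j)\leq h(z)\leq\sum_i h(z_i/z_j)$ if $z_j\neq0$. Both $h(f+f')$ and $h(ff')$ are at most $h(f)+h(f')$. The height of a root of a monic polynomial is at most the sum of the heights of its coefficients.

\begin{Lemma}\label{lemRel}
Let $L/k$ be a function field of genus $g$. Suppose that $f_1,\dots,f_s\in L^{\perf}$ are not all zero and are linearly dependent over $L^R$. Then they satisfy a nontrivial linear relation whose coefficients lie in $L^R$ and have height at most
\[
s\big(h(f_1:\dots:f_s)+gR\big).
\]
\end{Lemma}

\begin{proof}
After raising everything to a power of $p$ we may assume that $f_j\in L$ and $R\geq1$. The inclusion $L^R\subset L$ corresponds to a finite morphism $\pi\colon C\to C'$ of degree $R$, where $C'$ is a smooth curve of genus $g$. Up to a common factor the $f_j$ are sections of a line bundle $\mathcal L$ on $C$ of degree $h:=h(f_1:\dots:f_s)$. They define a map $\mathcal O_{C'}^s\to\pi_*\mathcal L$. The generic fibre of its kernel is the space of relations over $L^R$. If $\mathcal I$ is the image of this map then the Pl\"ucker point of the space of relations has height $R\deg\mathcal I$.

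Let $\alpha$ be the slope of $\mathcal I$. After extending the constants to $\overline k$, choose a line bundle $\mathcal M$ on $C'$ of degree $\lceil\alpha\rceil-g$. By Riemann--Roch, $\chi(\mathcal I\otimes\mathcal M^{-1})>0$. So there is a nonzero map $\mathcal M\to\pi_*\mathcal L$, and hence a nonzero map $\pi^*\mathcal M\to\mathcal L$. It follows that $R(\alpha-g)\leq h$, and therefore $R\deg\mathcal I\leq s(h+gR)$. Finally, the entries of a basis in reduced echelon form are, up to sign, quotients of Pl\"ucker coordinates.
\end{proof}

We now construct the limit mentioned in the introduction. Let $L_i/k_i$, for $i\geq1$, be function fields of genus $g_i$, and let $q_i$ be powers of $p$ tending to infinity. Fix a nonprincipal ultrafilter on the set of indices. The words ``almost all'' refer to this ultrafilter, and $u_i=O(v_i)$ means that there is a real constant $c$ with $u_i\leq cv_i$ for almost all $i$.

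\begin{Notation}\label{notLimit}
Let $\KK$ and $\kk$ be the ultraproducts of the $L_i^{\perf}$ and of the $k_i$. Let $\sigma$ be the automorphism $(f_i)\mapsto(f_i^{q_i})$ of $\KK$. For a sequence $H=(H_i)$ of positive real numbers and a sequence $R=(R_i)$ in $p^{\mathbf Z}$ define subfields of $\KK$ by
\begin{align*}
A_H&:=\{(f_i): h(f_i)=O(H_i)\},\\
B_R&:=\big\{(f_i): \text{there is a } j\geq 0 \text{ such that } f_i^{p^j}\in L_i^{R_i}\text{ for almost all }i\big\}.
\end{align*}
Let $\mathcal A$ be the set of all $A_H$ and $\mathcal B$ the set of all $B_R$.

A subspace $\Lambda$ over $\KK$ is given by subspaces $\Lambda_i$ over $L_i^{\perf}$ of the same dimension. We call $\Lambda$ \emph{long} if $\delta(\Lambda_i)>q_i^2(g_i+1)$ for almost all $i$.
\end{Notation}

\begin{Lemma}\label{lemFields}
Let $A\in\mathcal A$ and $B\in\mathcal B$.
\begin{enumerate}
\item The automorphism $\sigma$ permutes $\mathcal A$ and permutes $\mathcal B$. We have $\sigma^{-1}A\subset A$ and $\sigma B\subset B$. The field $A\cap B$ contains $\kk$, and $\KK$ is a regular extension of $A\cap B$.
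\item Let $\Lambda$ be long. Then $\sigma\Lambda$ and $\sigma^{-1}\Lambda$ are long. There are a smallest $A(\Lambda)\in\mathcal A$ and a smallest $B(\Lambda)\in\mathcal B$ over which $\Lambda$ is defined. The subspace $\Lambda$ is defined neither over $\sigma^{-1}A(\Lambda)$ nor over $\sigma B(\Lambda)$.
\item Suppose that some long subspace is defined over $A\cap B$. Let $A'\in\{A,\sigma^{-1}A\}$ and $B'\in\{B,\sigma B\}$. Then $A'$ and $B'$ are linearly disjoint over $A'\cap B'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $A=A_H$ and $B=B_R$.

(1) We have $\sigma A_H=A_{(q_iH_i)}$ and $\sigma B_R=B_{(q_iR_i)}$. Both $A$ and $B$ are perfect and contain $\kk$. The bound for the height of a root shows that $A$ is algebraically closed in $\KK$. Suppose that $(f_i)$ has degree $s$ over $B$. Then there is a $j$ such that almost every $f_i$ has degree at most $s$ over $L_i^{R_i/p^j}$. Since $f_i$ is purely inseparable over this field, it lies in $L_i^{R_i/p^{j+s}}$. So $B$ is algebraically closed in $\KK$ too. Hence $A\cap B$ is perfect and algebraically closed in $\KK$, which gives regularity.

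(2) The reduced height is invariant under Frobenius. A long subspace $\Lambda$ is defined over $A_H$ if and only if $h(\Lambda_i)=O(H_i)$, and over $B_R$ if and only if $R_i=O(\mu(\Lambda_i))$. Thus $A(\Lambda)=A_{(h(\Lambda_i))}$ and $B(\Lambda)=B_{(\mu(\Lambda_i))}$. The last claim follows since $q_i\to\infty$.

(3) Write $A'=A_{H'}$ and $B'=B_{R'}$ with $H_i'\geq H_i/q_i$ and $R_i'\leq q_iR_i$. If $\Lambda$ is long and defined over $A\cap B$, then
\[
g_iR_i'=O\big(g_iq_i\mu(\Lambda_i)\big)=O\big(h(\Lambda_i)/q_i\big)=O(H_i').
\]
Take finitely many elements of $A'$ that are linearly dependent over $B'$. For some $j$, their $i$-th components are linearly dependent over $L_i^{R'_i/p^j}$ for almost all $i$. Lemma~\ref{lemRel} gives relations over these fields with coefficients of height $O(H_i')$. They define a nontrivial relation over $A'\cap B'$.
\end{proof}

Next we need a way to count conditions on $\Phi$. Fix an algebraically closed field $\Omega\supset\KK$ of cardinality larger than that of $\KK$. The letters $E$ and $F$ denote subfields of $\Omega$ that contain $\kk$ and have at most the cardinality of $\KK$. A \emph{conjugate over $F$} of an object is its image under an automorphism of $\Omega$ fixing $\overline F$ pointwise. We use the word \emph{free} in the usual sense of algebraic independence of fields \cite[Chapter VIII]{Lang}, and we apply it to points and subspaces through their fields of definition. Each object that we consider has any finite number of conjugates over $F$ that are jointly free over $F$.

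For $z\in\PP^n(\Omega)$ let $\spn zF$ be the smallest subspace defined over $\overline F$ in which $z$ lies. All conjugates of $z$ over $F$ lie in it, and it increases when $F$ decreases. Free extensions of an algebraically closed field are linearly disjoint. Hence, for $E\subset F$,
\begin{equation}\label{eqFree}
\spn zF=\spn zE\qquad\text{if $z$ is free from $F$ over $E$.}
\end{equation}
If $z\in\PP^n(\KK)$ and $E=A\cap B$ with $A\in\mathcal A$ and $B\in\mathcal B$, then Lemma~\ref{lemFields}(1) shows that
\begin{equation}\label{eqDef}
\spn zE\text{ is defined over }E,\qquad\text{and}\qquad\sigma\spn zE=\spn{\sigma z}{\sigma E}.
\end{equation}

\begin{Definition}
A \emph{configuration} is a finite subset $T$ of $\PP^n(\Omega)\times\PP^n(\Omega)$. We write $T'$ and $T''$ for its images under the first and the second projection. We say that $T$ is \emph{separated in bidegree} $(\alpha,\beta)$ if it imposes $\#T$ independent conditions on forms of bidegree $(\alpha,\beta)$. It is then separated in all larger bidegrees.

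For a finite set $Q\subset\PP^n(\Omega)$ let $\td(Q)$ be the transcendence degree over $\FF_p$ of the field generated by the points of $Q$.
\end{Definition}

\begin{Lemma}\label{lemCount}
\leavevmode
\begin{enumerate}
\item Let $\Phi\in\mathcal P(\Omega)$ have coefficients that are algebraically independent over $\FF_p$. If $\Phi$ vanishes on a configuration $T$ that is separated in bidegree $(a,a)$, then $\#T\leq\td(T')+\td(T'')$.
\item We have $\td(Q)\leq n\,\#Q$. If $Q$ lies in a small subspace of dimension $c$, then $\td(Q)\leq nc+d\,\#Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The form $\Phi$ lies in a linear subspace of $\mathcal P$ of codimension $\#T$, which is defined over the field generated by the points of $T$. So $\dim\mathcal P\leq\td(T')+\td(T'')+\dim\mathcal P-\#T$.

(2) The first bound is clear. For the second, choose at most $c$ points of $Q$ which span the same subspace $\Lambda$ as $Q$. They contribute at most $nc$. The set $\nu^{-1}(\PP(\Lambda))$ is defined over the field that they generate. By Lemma~\ref{lemSmall} each further point contributes at most $d$.
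\end{proof}

\begin{Lemma}\label{lemCopy}
Let $T$ be separated in bidegree $(\alpha,\beta)$, and let $T'$ lie in a subspace $\Lambda$ of dimension $c$. Let $E\subset F$ be such that $\Lambda$ is free from $F$ over $E$. Let $f$ and $\kappa$ be positive integers, and suppose that $\dim\spn zE>fc$ for all $z\in T'$.

Let $(T_1,\Lambda_1),\dots,(T_b,\Lambda_b)$ be conjugates of $(T,\Lambda)$ over $F$ that are jointly free over $F$, where $b\leq\kappa f+1$. Then $(\Lambda_1,\dots,\Lambda_b)$ is free from $F$ over $E$, the $T_i$ are pairwise disjoint, and their union is separated in bidegree $(\alpha+\kappa d,\beta)$.

The same holds with the two factors interchanged.
\end{Lemma}

\begin{proof}
Let $e$ be the transcendence degree of $\Lambda$ over $E$, which is also its transcendence degree over $F$. The tuple $(\Lambda_1,\dots,\Lambda_b)$ has transcendence degree $be$ over $F$ and at most $be$ over $E$. This proves the first claim.

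Fix $i$ and let $G:=E(\Lambda_1,\dots,\Lambda_{i-1})$. Then $G$ is free from $F$ over $E$, and $GF$ is free from $T_i$ over $F$. Hence $G$ is free from $T_i$ over $E$. By \eqref{eqFree} we have $\dim\spn zG>fc$ for all $z\in T_i'$. So no point of $T_i'$ lies in a sum of at most $f$ of the subspaces $\Lambda_1,\dots,\Lambda_{i-1}$.

Divide these subspaces into $\kappa$ groups, possibly empty, of at most $f$ members. For each group choose a form of degree $d$ which vanishes on its members and at no point of $T_i'$. The product $P_i$ of these forms has bidegree $(\kappa d,0)$. It vanishes on $T_1,\dots,T_{i-1}$ and nowhere on $T_i$. Multiplying $P_i$ by forms of bidegree $(\alpha,\beta)$, we obtain forms that vanish on $T_1,\dots,T_{i-1}$ and take arbitrary values on $T_i$. The remaining claims follow.
\end{proof}

We will often take $f=\lfloor(c'-1)/c\rfloor$, where $c'>c$ is the common dimension of the $\spn zE$. Then $f\geq1$ and $c'\leq(f+1)c$, so that
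\begin{equation}\label{eqFloor}
f\geq c'/(2c).
\end{equation}
Note that passing from $T$ to a disjoint union of conjugates of $T$ increases neither $\#T'/\#T$ nor $\#T''/\#T$.

\begin{Lemma}\label{lemDouble}
Let $T$ be separated in bidegree $(\alpha,\beta)$, and suppose that all its elements are conjugates of one pair $(x,y)$ over $E$. Let $T'$ lie in $\Lambda$ and $T''$ in $\Lambda^*$, where $\Lambda$ and $\Lambda^*$ have dimension $c$ and are free from each other over $E$. Let $f_1$, $f_2$ and $\kappa$ be positive integers with $\dim\spn xE>f_1c$ and $\dim\spn yE>f_2c$.

Then there is a disjoint union of $\kappa^2f_1f_2$ conjugates of $T$ over $E$ which is separated in bidegree $(\alpha+\kappa d,\beta+\kappa d)$, whose first projection lies in a union of $\kappa f_1$ conjugates of $\Lambda$, and whose second projection lies in a union of $\kappa f_2$ conjugates of $\Lambda^*$.
\end{Lemma}

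\begin{proof}
Apply Lemma~\ref{lemCopy} to the first factor, with $F=E(\Lambda^*)$ and $b=\kappa f_1$. The second projection of the resulting configuration still lies in $\Lambda^*$. Moreover, $\Lambda^*$ is free from $F^*:=E(\Lambda_1,\dots,\Lambda_b)$ over $E$. Now apply Lemma~\ref{lemCopy} to the second factor of this configuration, with the field $F^*$ and $\kappa f_2$ conjugates.
\end{proof}

The following proposition is the main step.

\begin{Proposition}\label{prpMain}
Let $\Phi\in\mathcal P(\kk)$ have coefficients that are algebraically independent over $\FF_p$. Let $x\in\PP^n(\KK)$ satisfy $\Phi(x,\sigma x)=0$. Then $x$ lies in a small subspace over $\KK$ which is not long.
\end{Proposition}

\begin{proof}
Put $y:=\sigma x$, $M:=4d$, $N:=2^r$ and $\ell:=\lfloor r/2\rfloor+1$. Our assumptions on $r$, $n$ and $a$ give
\begin{equation}\label{eqConst}
4n\leq N<4^\ell,\qquad N^{\ell+1}\leq N^r=2^d,\qquad \ell Md\leq a.
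\end{equation}
All configurations below consist of conjugates of $(x,y)$ over $\kk$, so $\Phi$ vanishes on them. They are separated in bidegree $(\ell Md,\ell Md)$, so Lemma~\ref{lemCount} applies to them.

Suppose that every small subspace over $\KK$ containing $x$ is long. Then the same holds for $y$, and in particular $x$ and $y$ are long. Put
\[
A_0:=A(x),\qquad B_0:=B(y)=\sigma B(x),\qquad E_0:=A_0\cap B_0,
\]
and let $u:=\dim\spn x{E_0}$ and $v:=\dim\spn y{E_0}$. By Lemma~\ref{lemFields}(3) the fields $A_0$ and $B_0$ are free over $E_0$. By Lemma~\ref{lemFields}(2) neither $x$ nor $y$ is defined over $E_0$, so $u,v\geq2$ by \eqref{eqDef}.

We use no properties of $\KK$ other than Lemma~\ref{lemFields}. That lemma is unchanged if we interchange $\mathcal A$ with $\mathcal B$ and $\sigma$ with $\sigma^{-1}$. If we also interchange $x$ with $y$ and the two sets of variables of $\Phi$, then $E_0$ is unchanged while $u$ and $v$ are interchanged. Hence it suffices to treat the following two cases.

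\medskip\noindent\emph{Case 1: $u>N$.}
Choose automorphisms $\tau_1,\dots,\tau_N$ of $\Omega$ over $\overline{B_0}$ such that the fields $\tau_i\KK$ are jointly free over $B_0$. For a subspace $\Lambda$ over $\KK$ put $\Sigma(\Lambda):=\sum_i\tau_i\Lambda$.

For $j=0,1,\dots,\ell$ we construct a subspace $\Lambda_j$ and a configuration $T_j$. The subspace $\Lambda_j$ contains $x$, is defined over $B(x)$ and has dimension $c_j\leq N^j$. So it is small, and therefore long. With $E_j:=A(\Lambda_j)\cap B_0$ we require the following.
\begin{itemize}
\item[(a)] We have $\sigma\Lambda_j\subset\spn y{E_j}$, and the elements of $T_j$ are conjugates of $(x,y)$ over $E_j$.
\item[(b)] The set $T_j'$ lies in $\Sigma(\Lambda_j)$ and $T_j''$ lies in $\sigma\Lambda_j$.
\item[(c)] The configuration $T_j$ is separated in bidegree $(d,jMd)$, and $\#T_j\geq4^jNc_j$.
\item[(d)] We have $\#T_j''\leq\#T_j/N$. If $j\geq1$ then $\#T_j'\leq\#T_j/M$.
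\end{itemize}
Take $\Lambda_0:=x$ and $T_0:=\{(\tau_ix,y):1\leq i\leq N\}$. The conditions hold by Lemma~\ref{lemCopy}, applied with $E=E_0$, $F=B_0$, $f=N$ and $\kappa=1$.

Suppose that $j<\ell$ and that $\Lambda_j$ and $T_j$ are given. Put $\Lambda_{j+1}:=\sigma^{-1}\spn y{E_j}$. This subspace contains $\Lambda_j$ by (a). It is defined over $\sigma^{-1}E_j=\sigma^{-1}A(\Lambda_j)\cap B(x)$. Since $\Lambda_j$ is not defined over this field, we have $c_{j+1}>c_j$.

By Lemma~\ref{lemFields}(3) the subspace $\Lambda_j$ is free from $B_0$ over $E_j$. Counting transcendence degrees as in Lemma~\ref{lemCopy}, we see that
\[
F:=E_j(\tau_1\Lambda_j,\dots,\tau_N\Lambda_j)
\]
is free from $B_0$ over $E_j$. Since $\sigma\Lambda_j$ is defined over $B_0$, it is free from $F$ over $E_j$. Apply Lemma~\ref{lemCopy} to the second factor of $T_j$, with $f=\lfloor(c_{j+1}-1)/c_j\rfloor$, $\kappa=M$ and $b=Mf$. Let $T_{j+1}$ be the resulting union.

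Then $T_{j+1}'$ lies in $\Sigma(\Lambda_j)$, because this subspace is defined over $F$, and $T''_{j+1}$ lies in $\spn y{E_j}$. This gives (b). Condition (c) follows from \eqref{eqFloor} and $M\geq8$. For $j=0$ the points $\tau_ix$ are defined over $F$, so $\#T_1'=N\leq\#T_1/M$. The other inequalities in (d) are inherited from $T_j$.

The subspace $\Sigma(\Lambda_j)$ has dimension at most $Nc_j\leq N^{\ell}$, so it is small. Lemma~\ref{lemCount} yields
\[
\#T_{j+1}\leq nNc_j+d\,\#T_{j+1}'+n\,\#T_{j+1}''\leq nNc_j+\tfrac12\#T_{j+1}.
\]
Together with (c) this gives
\begin{equation}\label{eqCaseOne}
4^{j+1}c_{j+1}\leq2nc_j\leq Nc_j.
\end{equation}
In particular $c_{j+1}\leq N^{j+1}$, so $\Lambda_{j+1}$ is long. We have $A(\Lambda_{j+1})\subset A(\Lambda_j)$, hence $E_{j+1}\subset E_j$, and (a) follows. This completes the construction. For $j+1=\ell$ the inequality \eqref{eqCaseOne} contradicts $4^\ell>N$.

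\medskip\noindent\emph{Case 2: $u\leq N$ and $v\leq N$.}
Call a configuration $T$ \emph{balanced} if $\#T'$ and $\#T''$ are at most $\#T/M$. Suppose that $T$ is balanced and that each of $T'$ and $T''$ lies in a subspace of dimension at most $c\leq2^d$. Then Lemma~\ref{lemCount} gives $\#T\leq2nc+\frac12\#T$, and hence
\begin{equation}\label{eqBalanced}
\#T\leq Nc.
\end{equation}

For $j=1,\dots,\ell$ we construct a field $F_j$ of the form $A\cap B$, with $A\in\mathcal A$ and $B\in\mathcal B$, and a configuration $T_j$. The subspace $\Lambda_j:=\spn x{F_j}$ has dimension $c_j\leq N^{j+1}$. So it is small, and therefore long. Put $E_j:=A(\Lambda_j)\cap\sigma B(\Lambda_j)$. Since $A(\Lambda_j)\subset A\subset\sigma A$ and $\sigma B(\Lambda_j)\subset\sigma B\subset B$, we have
\begin{equation}\label{eqNested}
E_j\subset F_j\cap\sigma F_j.
\end{equation}
We require the following.
\begin{itemize}
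\item[(e)] The elements of $T_j$ are conjugates of $(x,y)$ over $E_j$. The set $T_j'$ lies in $\Lambda_j$ and $T_j''$ lies in $\sigma\Lambda_j$.
\item[(f)] The configuration $T_j$ is balanced and separated in bidegree $(jMd,jMd)$, and $\#T_j\geq4^jc_j$.
\end{itemize}
For $j=\ell$ this contradicts \eqref{eqBalanced}, because $4^\ell>N$.

To start, put $F_1:=\sigma^{-1}A_0\cap B_0=E_0\cap\sigma^{-1}E_0$. We claim that $c_1\leq uv$. The subspace $\spn x{\sigma^{-1}E_0}$ has dimension $v$ and is defined over $\sigma^{-1}A_0$. By Lemma~\ref{lemFields}(3) it is free from $B_0$, and hence from $E_0$, over $F_1$. Suppose that $c_1>uv$. Apply Lemma~\ref{lemCopy} to $\{(x,y)\}$ and this subspace, with $E=F_1$, $F=E_0$, $f=u$, $\kappa=1$ and $b=u+1$. We obtain $u+1$ conjugates of $x$ over $E_0$ that impose independent conditions on forms of degree $d$. This is impossible, since they all lie in $\spn x{E_0}$. So $c_1\leq uv\leq N^2$.

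Let $T_1$ be the configuration obtained by applying Lemma~\ref{lemDouble} to $\{(x,y)\}$, with $\Lambda=x$, $\Lambda^*=y$, $E=E_0$, $f_1=u-1$, $f_2=v-1$ and $\kappa=M$. Its projections have at most $M(u-1)$ and $M(v-1)$ elements, and
\[
\#T_1=M^2(u-1)(v-1)\geq4uv\geq4c_1.
\]
So (f) holds. The fields $F_1$, $\sigma F_1$ and $E_1$ are contained in $E_0$, so (e) holds.

Suppose that $j<\ell$ and that $F_j$ and $T_j$ are given. By Lemma~\ref{lemFields}(3) the subspaces $\Lambda_j$ and $\sigma\Lambda_j$ are free from each other over $E_j$. Put
\[
\Lambda^-:=\spn x{E_j},\qquad\Lambda^+:=\spn x{\sigma^{-1}E_j}=\sigma^{-1}\spn y{E_j}.
\]
Both contain $\Lambda_j$ by \eqref{eqNested}. The inclusions are strict by Lemma~\ref{lemFields}(2), since $\Lambda^-$ is defined over $\sigma B(\Lambda_j)$ and $\Lambda^+$ is defined over $\sigma^{-1}A(\Lambda_j)$.

Suppose that both have dimension larger than $Nc_j$. Apply Lemma~\ref{lemDouble} to $T_j$, with $f_1=f_2=N$ and $\kappa=1$. We obtain a balanced configuration with $N^2\#T_j$ elements. Each of its projections lies in a subspace of dimension at most $Nc_j\leq N^{\ell+1}\leq2^d$. Now \eqref{eqBalanced} gives $\#T_j\leq c_j$, contrary to (f).

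So one of $\Lambda^-$ and $\Lambda^+$ has dimension at most $Nc_j$, and we take it as $\Lambda_{j+1}$. If it is $\Lambda^-$, put $F_{j+1}:=E_j$ and apply Lemma~\ref{lemCopy} to the first factor of $T_j$, with $F=E_j(\sigma\Lambda_j)$. If it is $\Lambda^+$, put $F_{j+1}:=\sigma^{-1}E_j$ and apply Lemma~\ref{lemCopy} to the second factor of $T_j$, with $F=E_j(\Lambda_j)$. In both cases take $E=E_j$, $f=\lfloor(c_{j+1}-1)/c_j\rfloor$, $\kappa=M$ and $b=Mf$, and let $T_{j+1}$ be the resulting union.

In the first case the projections of $T_{j+1}$ lie in $\Lambda^-$ and $\sigma\Lambda_j$. In the second case they lie in $\Lambda_j$ and $\sigma\Lambda^+$. Moreover, $E_{j+1}\subset F_{j+1}\cap\sigma F_{j+1}\subset E_j$. So (e) holds. Condition (f) follows from Lemma~\ref{lemCopy}, \eqref{eqFloor} and $M\geq8$. This completes the construction and the proof.
\end{proof}

Returning from the limit to individual function fields, we obtain:

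\begin{Theorem}\label{thmHeight}
Let $r\geq4$, $n\leq2^{r-2}$ and $a\geq4r^5$. There are a dense open subset $U\subset\mathcal P$ and an integer $q_0$ with the following property. Let $L/k$ be a function field of genus $g$, let $\Phi\in U(k)$ and let $q\geq q_0$ be a power of $p$. Then every $x\in X_{\Phi,q}(L)$ lies in a small subspace $\Lambda$ over $L^{\perf}$ with
\[
\delta(\Lambda)\leq q^2(g+1).
\]
\end{Theorem}

\begin{proof}
Enumerate the nonzero polynomial functions on $\mathcal P$ with coefficients in $\FF_p$. Let $U_i$ be the open set on which the first $i$ of them do not vanish. If the theorem is false then for each $i$ there is a counterexample $(L_i/k_i,\Phi_i,q_i,x_i)$ with $\Phi_i\in U_i(k_i)$ and $q_i\geq i$.

Form $\KK$ as in Notation~\ref{notLimit}. The $\Phi_i$ define a form $\Phi\in\mathcal P(\kk)$ whose coefficients are algebraically independent over $\FF_p$. The $x_i$ define a point $x$ with $\Phi(x,\sigma x)=0$. By Proposition~\ref{prpMain}, for almost all $i$ the point $x_i$ lies in a small subspace of reduced height at most $q_i^2(g_i+1)$. This contradicts the choice of $x_i$.
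\end{proof}

\begin{Corollary}\label{corPoints}
Let $U$ and $q_0$ be as in Theorem~\ref{thmHeight}. Let $\FF$ be a finite field, $\Phi\in U(\FF)$ and $q\geq q_0$. For every global function field $L\supset\FF$ there is a closed subset $Z\subset\PP^n_{\FF_p}$ of dimension at most $r^2$ such that $X_{\Phi,q}(L)\subset Z(L)$.
\end{Corollary}

\begin{proof}
Let $k$ be the field of constants of $L$ and let $g$ be its genus. Since $k$ is finite, the set $\mathcal S$ of small subspaces over $L$ of height at most $q^2(g+1)$ is finite, by the Northcott property.

For $\Lambda\in\mathcal S$ the closed subset $\nu^{-1}(\PP(\Lambda))$ of $\PP^n_L$ has dimension at most $d-1$. So its residue fields have transcendence degree at most $d$ over $\FF_p$. Hence the closure of its image in $\PP^n_{\FF_p}$ has dimension at most $d=r^2$. Let $Z$ be the union of these finitely many closures.

Let $x\in X_{\Phi,q}(L)$. Take $\Lambda$ as in Theorem~\ref{thmHeight} and let $\mu$ be its level. Then $\Lambda^{1/\mu}$ belongs to $\mathcal S$ and contains $x^{1/\mu}$. So $x^{1/\mu}\in Z(L^{\perf})$. Since $Z$ is defined over $\FF_p$, it follows that $x\in Z(L)$.
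\end{proof}

We can now compare with Theorem~\ref{thmCheng}.

\begin{Corollary}\label{corCheng}
If $r\geq9$ and $a\geq4r^5$ then $n_0(a)>2^{r-2}$.
\end{Corollary}

\begin{proof}
Take $n=2^{r-2}$, so that $n-1>r^2$. Let $q$ be large and let $\Phi\in U(\overline\FF_p)$ be general. If $X_{\Phi,q}$ were unirational then a parametrization would be defined over a finite field $\FF$, and $X_{\Phi,q}(\FF(t))$ would be Zariski dense. This contradicts Corollary~\ref{corPoints}.
\end{proof}

\begin{Remark}
The proof of Theorem~\ref{thmHeight} does not give an explicit value for $q_0$ or explicit equations for the complement of $U$. The finiteness of the field of constants is used only in Corollary~\ref{corPoints}. It is necessary there, since over $\overline\FF_p(t)$ the constant points are already dense.
\end{Remark}

\section{Case of rationally connected hypersurfaces}\label{secRC}

In this section we work over $k=\overline\FF_p$. Fix integers $m\geq2$, $a\geq2$ and $n\geq2(am)^3$, and a power $q\geq m$ of $p$. We look for rational curves on $X_{\Phi,q}$ of the form $t\mapsto\xi(t,t^q)$, where $\xi$ is a vector of polynomials of low degree in two variables. The number of conditions that we impose on $\xi$ does not depend on $q$.

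\begin{Notation}\label{notPoly}
Put $e:=m-1$ and fix distinct elements $\lambda_1,\dots,\lambda_m$ of $\FF_q$. Let $S\subset k[t_0,t_1]$ be the space of polynomials of degree at most $e$ in each variable. Let $W\subset k[t_0,t_1,t_2]$ be the space of polynomials whose degrees in the three variables are at most $(ae,2ae,ae)$. Let $S_0\subset S$ consist of the polynomials vanishing at all $(\lambda_i,\lambda_i)$, and $W_0\subset W$ of those vanishing at all $(\lambda_i,\lambda_i,\lambda_i)$. Both have codimension $m$.

We have $\dim S=m^2$ and $w:=\dim W=(ae+1)^2(2ae+1)\leq2(am-1)^3$. In particular, $m^2+w\leq n$.
\end{Notation}

For $\xi\in S^{n+1}$ let $\xi^{(q)}$ be obtained by raising all coefficients to the $q$-th power, and put
\[
\Psi(\Phi,\xi):=\Phi\big(\xi(t_0,t_1);\,\xi^{(q)}(t_1,t_2)\big)\in W.
\]
We have $\xi(t,t^q)^q=\xi^{(q)}(t^q,t^{q^2})$. So if $\Psi(\Phi,\xi)=0$, then $t\mapsto\xi(t,t^q)$ maps the affine line into the cone over $X_{\Phi,q}$, and it maps $\lambda_i$ to $\xi(\lambda_i,\lambda_i)$.

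\begin{Proposition}\label{prpRC}
For general $\Phi\in\mathcal P(k)$ the hypersurface $X_{\Phi,q}$ is smooth, and $m$ general points of it lie on an irreducible rational curve.
\end{Proposition}

\begin{proof}
The linear system of the $X_{\Phi,q}$ is the product of the very ample system $|\mathcal O(a)|$ with a base point free system. So it embeds $\PP^n$, and its general member is smooth by Bertini's theorem.

Let $\Xi\subset S^{n+1}$ be the open set of those $\xi$ whose components span $S$. For $\xi\in\Xi$ the linear map $\Phi\mapsto\Psi(\Phi,\xi)$ is onto $W$, because every monomial in $W$ is a product of $a$ monomials from $S$ in $(t_0,t_1)$ and $a$ monomials from $S$ in $(t_1,t_2)$. Hence
\[
I:=\{(\Phi,\xi)\in\mathcal P\times\Xi:\Psi(\Phi,\xi)=0\}
\]
is a vector bundle over $\Xi$. It is irreducible of dimension $\dim\mathcal P+(n+1)m^2-w$.

Let $J$ be the variety of tuples $(\Phi,v_1,\dots,v_m)$, where $v_1,\dots,v_m\in k^{n+1}$ are linearly independent and $\Phi(v_i;v_i^q)=0$ for all $i$. These are $m$ independent linear conditions on $\Phi$. So $J$ is irreducible of dimension $\dim\mathcal P+(n+1)m-m$. Consider the morphism
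\[
\varepsilon\colon I\to J,\qquad(\Phi,\xi)\mapsto\big(\Phi,\xi(\lambda_1,\lambda_1),\dots,\xi(\lambda_m,\lambda_m)\big).
\]
We show that $\varepsilon$ is dominant. It suffices to find a point $(\Phi_0,\xi_0)\in I$ at which the fibre of $\varepsilon$ has dimension at most
\begin{equation}\label{eqFibre}
\dim I-\dim J=(n+1)(m^2-m)-(w-m).
\end{equation}

By Lemma~\ref{lemPoly} the space $W_0$ has a basis $b_1,\dots,b_{w-m}$ in which each $b_l$ has one of the forms
\[
\varphi_l(t_0,t_1)\,G_l\qquad\text{or}\qquad\varphi_l(t_1,t_2)\,G_l.
\]
Here $\varphi_l\in S_0$ has coefficients in $\FF_q$. The monomial $G_l$ has degrees at most $((a-1)e,(2a-1)e,ae)$ for an element of the first kind, and at most $(ae,(2a-1)e,(a-1)e)$ for an element of the second kind.

Let the first $m^2$ components of $\xi_0$ be the monomials in $S$, and let the other components be zero. Write $z_1,\dots,z_{w-m}$ for the next $w-m$ of the coordinates $x_i$, and $z_1',\dots,z_{w-m}'$ for the corresponding coordinates $y_i$. We can write
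\[
G_l=\widetilde G_l\big(\xi_0(t_0,t_1);\xi_0(t_1,t_2)\big),
\]
where $\widetilde G_l$ is a monomial in the first $m^2$ of the $x_i$ and of the $y_i$. It has bidegree $(a-1,a)$ for the first kind and $(a,a-1)$ for the second kind. Put
\[
\Phi_0:=\sum_{\text{first kind}}z_l\widetilde G_l+\sum_{\text{second kind}}z_l'\widetilde G_l.
\]
Then $(\Phi_0,\xi_0)\in I$. The fibre of $\varepsilon$ through this point is open in the zero set $Y$ of $\Psi(\Phi_0,\cdot)$ in the affine space $\xi_0+S_0^{n+1}$. This affine space has dimension $(n+1)(m^2-m)$.

For $s\in k^{w-m}$ let $\xi_s$ be obtained from $\xi_0$ by replacing the $z_l$-component with $s_l\varphi_l$, for all $l$. Then
\[
\Psi(\Phi_0,\xi_s)=\sum_{\text{first kind}}s_lb_l+\sum_{\text{second kind}}s_l^qb_l,
\]
which vanishes only for $s=0$. So $Y$ meets an affine subspace of dimension $w-m$ in the single point $\xi_0$. Hence the dimension of $Y$ at $\xi_0$ is at most \eqref{eqFibre}, and $\varepsilon$ is dominant.

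The image of $\varepsilon$ therefore contains a dense open subset $J^\circ$ of $J$. For general $\Phi$ the fibre of $J$ over $\Phi$ meets $J^\circ$. This fibre is open in the $m$-th power of the cone over the irreducible variety $X_{\Phi,q}$. So $m$ general points of $X_{\Phi,q}$ lie on one of the curves $t\mapsto\xi(t,t^q)$ with $(\Phi,\xi)\in I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $U$ and $q_0$ be as in Theorem~\ref{thmHeight}, and let $q\geq\max(q_0,m)$. Take $\Phi$ in the intersection of $U$ with the dense open set of Proposition~\ref{prpRC}. The first statement is Proposition~\ref{prpRC}. The second follows from Corollary~\ref{corPoints}, since $\dim X=n-1>r^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corAll}]
Let $K$ be a global function field of characteristic $p$, and let $X/\FF$ be as in Theorem~\ref{thmMain}. Let $X'$ be the Weil restriction of $X$ from $\FF$ to $\FF_p$. Over $\FF$ it is the product of the Galois conjugates of $X$. So it is smooth, projective and rationally connected, and $X'_{\FF}$ maps onto $X$.

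Suppose that $X'(L)$ is dense for some finite extension $L/K$. After enlarging $L$ we may assume that $L\supset\FF$. Then $X(L)$ is dense, a contradiction. So $X'_K$ has the required properties.
\end{proof}

\begin{Remark}
The canonical bundle of a smooth $X_{\Phi,q}$ is $\mathcal O(a(q+1)-n-1)$, which is ample for large $q$. So none of the rational curves constructed above is free. This explains why the smoothing techniques of \cite{KMM}, which produce curves through arbitrarily many points from curves through two points, do not apply to them.
\end{Remark}

\appendix

\section{Polynomials vanishing at points of the diagonal}\label{appPoly}

We keep Notation~\ref{notPoly}. The following lemma provides the basis used in the proof of Proposition~\ref{prpRC}.

\begin{Lemma}\label{lemPoly}
The space $W_0$ is spanned by the following products, where $\varphi$ runs over the elements of $S_0$ with coefficients in $\FF_q$:
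\begin{enumerate}
\item $\varphi(t_0,t_1)G$, with $G$ a monomial of degrees at most $((a-1)e,(2a-1)e,ae)$;
\item $\varphi(t_1,t_2)G$, with $G$ a monomial of degrees at most $(ae,(2a-1)e,(a-1)e)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $W_1\subset W_0$ be the span of these products. Since $S_0$ is defined over $\FF_q$, we may allow arbitrary $\varphi\in S_0$.

Take $\varphi=(t_0-t_1)t_0^it_1^j$ with $0\leq i,j\leq e-1$. We find that two monomials in $W$ are congruent modulo $W_1$ if one arises from the other by moving one unit of degree between $t_0$ and $t_1$, or between $t_1$ and $t_2$. A unit can also be moved from $t_0$ to $t_2$ in two steps within $W$. If the exponent of $t_1$ is less than $2ae$, then move first from $t_0$ to $t_1$. Otherwise move first from $t_1$ to $t_2$. Hence any two monomials in $W$ of the same total degree are congruent modulo $W_1$. So $W_1$ contains the kernel of the restriction map
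\[
\rho\colon W\to k[t],\qquad t_0,t_1,t_2\mapsto t.
\]

Let $P:=\prod_{i=1}^m(t-\lambda_i)$. The space $\rho(W_0)$ consists of multiples of $P$ of degree at most $4ae$. The restriction of $S_0$ to the diagonal consists of all multiples of $P$ of degree at most $2e$, and $2e\geq m$. The monomials $G$ in (1) restrict to all $t^j$ with $0\leq j\leq4ae-2e$. So $\rho(W_1)$ contains all multiples of $P$ of degree at most $4ae$. It follows that $W_1=W_0$.
\end{proof}

\end{document}
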